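# On a Dimension-Free Bernstein's Inequality at the Free Edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a sum of independent, centered, self-adjoint random matrices of norm at most $U$, and let $r$ be the effective rank of $\mathbb ES^2$. We prove that $\|S\|$ exceeds the norm of the associated free model by more than $t$ with probability at most $Cr\exp(-ct^2/(\kappa^2+Ut))$. The parameter $\kappa$ measures commutativity and never exceeds $\sigma=\|\mathbb ES^2\|^{1/2}$. Up to absolute constants, the bound contains Minsker's inequality. For given $r$, its error term involves neither the ambient dimension nor $\sigma$, even logarithmically. It therefore holds for Hilbert–Schmidt operators.

**Keywords:** Bernstein's inequality, effective rank, intrinsic freeness, Poisson chaos.

## 1. Introduction

Many questions in statistics and numerical linear algebra require a bound for the norm of $S=\sum_{i=1}^nX_i$, where the $X_i\in\mathbb C^{d\times d}$ are independent, centered and self-adjoint, with $\|X_i\|\le U$. The standard tool is the matrix Bernstein inequality [AW02, Oli10, Tro12], which carries the factor $d$. Following work of Hsu, Kakade and Zhang [HKZ12], Minsker [Min17] replaced $d$ by the effective rank $r=\operatorname{tr}\mathbb ES^2/\sigma^2$:
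$$\mathbb P(\|S\|>t)\le 14\,r\exp\Big(-\frac{t^2/2}{\sigma^2+Ut/3}\Big)\quad\text{if } t^2\ge\sigma^2+Ut/3.\tag{1.1}$$
The constant was later improved in [Tro15, MR26]. All these bounds have leading term $\sigma\sqrt{\log r}$, which is too large for many noncommutative models.

Bandeira, Boedihardjo and van Handel [BBvH23] and Brailovskaya and van Handel [BvH24] showed that the correct leading term is often the norm of a free model $S_{\rm free}$, which lies in $[\sigma,2\sigma]$. The best general estimate of this kind known to us combines the Gaussian bound of Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [BKN+26] with Tropp's comparison theorem [Tro26]. Writing $L=\log(2d)$ and $v^2$ for the norm of the covariance of the entries of $S$, it reads
$$\mathbb E\|S\|\le\|S_{\rm free}\|+C\big(v\sqrt L+UL+\sigma^{1/3}(v^2L)^{1/3}+\sqrt{U\sigma L}\big).\tag{1.2}$$
Further operator-theoretic Bernstein bounds are announced in [BKN+26]. Estimate (1.2) is void in infinite dimension, and truncation does not repair this. A long random vector has effective rank $2$ after dilation, although its norm depends on all of its coordinates.

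We obtain the sharp leading term and the effective rank simultaneously:
$$\mathbb E\|S\|\le\|S_{\rm free}\|+C\big(\kappa\sqrt{\log(2r)}+U\log(2r)\big),\qquad \kappa\le\min(\sigma,v).\tag{1.3}$$
Thus the two terms of (1.2) containing $\sigma$ disappear, and $d$ becomes $r$.

Several ingredients come from earlier work. The Fock space estimates and the parameter $\kappa$ are adapted from [BKN+26]. Our Poisson comparison follows the scalar one of Utev [Ute85] and the use of Lindeberg's method in [Tro26], and it rests on a theorem of Heinävaara [Hei25]. The quadratic pencil in Appendix A is inspired by Ihara–Bass identities [BC19]. Lehner's formula also serves as a potential function in [Kat26].

Section 2 collects notation and background. Section 3 contains the main results, and Section 4 gives examples. Two lemmas are proved in the appendices.

## 2. Preliminaries

### 2.1. Definitions and notation

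We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_{\rm F}$ for the operator, nuclear and Frobenius norms, and identify scalars with multiples of $I$. The letters $C,c$ denote positive absolute constants that may change from line to line.

The *covariance map* of a centered self-adjoint random matrix $S$ is
$$\eta(B)=\mathbb E\,SBS=\sum_jA_jBA_j .$$
The *coefficients* $A_j$ are self-adjoint. They are unique up to adding zeros and applying a real orthogonal transformation. Put
$$V=\eta(I),\quad \sigma^2=\|V\|,\quad r=\frac{\operatorname{tr}V}{\sigma^2},\quad v^2=\sup_{\|M\|_{\rm F}\le1}\mathbb E|\operatorname{tr}MS|^2 .$$

**Definition 2.1.** For self-adjoint $A$, let
$$\Lambda(A,\eta)=\inf_{K\succ0}\lambda_{\max}\big(A+K+\eta(K^{-1})\big),\qquad \Lambda=\Lambda(0,\eta).$$
Let $\kappa$ be the least number such that, for all matrices $B$ and vectors $x_i,y_j$,
$$\Big|\sum_{i,j}\langle x_i,A_jBA_iy_j\rangle\Big|\le\kappa^2\|B\|\Big(\sum_i\|x_i\|^2\Big)^{1/2}\Big(\sum_j\|y_j\|^2\Big)^{1/2}.\tag{2.1}$$

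Both quantities depend on $S$ only through $\eta$. Let $S_{\rm free}=\sum_jA_j\otimes s_j$, with $s_j$ free semicircular elements. By Lehner's formula [Leh99], $\Lambda(A,\eta)$ is the top of the spectrum of $A\otimes1+S_{\rm free}$, and $\Lambda=\|S_{\rm free}\|$. Our proofs use only the variational definition. The parameter of [BKN+26] involves only $B=I$.

### 2.2. Tools from linear algebra and probability

**Fact 1.**

(a) $\Lambda(A,\eta)\ge\lambda_{\max}(A)$ and $\sigma\le\Lambda\le2\sigma$.

(b) $\kappa\le\min(\sigma,v)$.

(c) $\sum_j|\langle x,A_jy\rangle|^2\le\kappa^2\|x\|^2\|y\|^2$, and hence $\|\eta(B)\|\le\kappa^2\|B\|_1$.

(d) For self-adjoint $T$, the coefficients $TA_jT$ have parameter at most $\|T\|^2\kappa$.

*Proof.* (a) The first claim is clear, and $K=\sigma I$ gives $\Lambda\le2\sigma$. If $K+\eta(K^{-1})\preceq\lambda$, then $K^{-1}\succeq1/\lambda$, so $V\preceq\lambda^2$.

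(b) Apply the Cauchy–Schwarz inequality to two forms of the sum in (2.1). The first is $\sum\langle A_jx_i,BA_iy_j\rangle$. The second is $\sum_{a,b,c}(BM_a)_{bc}(M'_c)_{ab}$, where $M_a=\sum_i\overline{x_{i,a}}A_i$ and $M_c'=\sum_jy_{j,c}A_j$. For the second, use $\|\sum c_iA_i\|_{\rm F}^2\le v^2\sum|c_i|^2$.

(c) For unit $x,y$, take $B=xx^*$ and $x_i=y_i=\langle x,A_iy\rangle y$ in (2.1).

(d) This is immediate from (2.1). ∎

**Fact 2** ([Hei25]). If $f$ is smooth with $f^{(4)}\ge0$, and $M,x$ are self-adjoint, then $s\mapsto\operatorname{tr}f(M+sx)$ has a nonnegative fourth derivative.

A *Poisson sum with jumps at most $b$* is the sum $Y=\sum_ax_a$ of the points of a Poisson process whose intensity $\mu$ is finite, is carried by $\{x=x^*:\|x\|\le b\}$, and satisfies $\int x\,d\mu=0$. Its covariance map is $\int xBx\,d\mu$. We use Mecke's formula, the Wiener–Itô chaos decomposition, and the Poincaré inequality
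$$\operatorname{Var}g(Y)\le\mathbb E\int|g(Y+x)-g(Y)|^2d\mu;$$
see [LP17].

**Fact 3.** Let $Y$ be a Poisson sum with jumps at most $b$ and covariance map $\delta\eta$. Multiplication by $Y$ on $L^2(\Omega;\mathbb C^d)$ equals $\mathbf a+\mathbf a^*+\mathbf n$, where $\mathbf a$ lowers the order of a chaos by one and $\mathbf n$ preserves it. On the sum of the chaoses of order at most $p$,
$$\|\mathbf n\|\le pb,\qquad\|\mathbf aB\mathbf a^*-\delta\eta(B)\|\le\delta\kappa^2p\|B\|,\qquad\sum_j\|\mathbf aBA_j\varphi\|^2\le\delta\kappa^4p\|B\|^2\|\varphi\|^2 .$$

*Proof.* Choose linearly independent coefficients. Then $x=\sqrt\delta\sum_jf_j(x)A_j$ for $\mu$-almost every $x$, with $f_j$ orthonormal in $L^2(\mu)$. The product formula for Wiener–Itô integrals gives the decomposition. Here $\mathbf a=\sqrt\delta\sum_jA_j\beta_j$, where $\beta_j$ is the annihilation operator of $f_j$, and $\mathbf n$ multiplies a kernel of order $k$ by $x_1+\dots+x_k$.

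We have $\beta_i\beta_j^*=1_{i=j}+\beta_j^*\beta_i$, and $\sum_j\beta_j^*\beta_j\le p$ on the subspace considered. Therefore
$$\langle\varphi',(\mathbf aB\mathbf a^*-\delta\eta(B))\varphi\rangle=\delta\sum_{i,j}\langle\beta_j\varphi',A_iBA_j\beta_i\varphi\rangle,\qquad \mathbf aBA_j\varphi=\sqrt\delta\sum_iA_iBA_j\beta_i\varphi .$$
Now apply (2.1). ∎

**Fact 4.** Poisson sums with jumps at most $b$, centered Gaussian matrices, and independent sums of these are limits in law of sums of independent centered matrices of norm at most $b$ with the same covariance map.

This follows from the binomial approximation and the central limit theorem. Each theorem below, once proved, therefore applies to such limits.

## 3. Main results

Throughout this section, $S=\sum_{i=1}^nX_i$, where the $X_i\in\mathbb C^{d\times d}$ are independent, centered and self-adjoint, and $\|X_i\|\le U$ almost surely. We write
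$$h(t)=\frac{t^2}{\kappa^2+Ut}.$$

**Theorem 3.1.** For every $t>0$,
$$\mathbb P\big(\|S\|\ge\|S_{\rm free}\|+t\big)\le C\,r\exp\Big(-\frac{c\,t^2}{\kappa^2+Ut}\Big).$$

**Remark 1.** Since $\|S_{\rm free}\|\le2\sigma$ and $\kappa\le\sigma$, the theorem implies (1.1) with other absolute constants. Integrating the tail gives (1.3). Wigner matrices show that the coefficient $1$ of $\|S_{\rm free}\|$ in (1.3) is optimal. Diagonal matrices with nearly Gaussian entries show that the order $\kappa\sqrt{\log r}$ is optimal. The weak variance cannot be substituted for $\kappa^2$ [BBvH23, Section 8].

**Remark 2.** We do not track the constants, so (1.1) may be numerically better when $\kappa$ is comparable to $\sigma$. We prove no matching lower deviation bound. Nor do we determine the optimal refinement of Bennett type for $t\gg\kappa^2/U$.

The first half of the proof establishes a bound that allows an arbitrary mean, at the price of a larger prefactor.

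**Theorem 3.2.** For every self-adjoint $A$ and every $t>0$,
$$\mathbb P\big(\lambda_{\max}(A+S)\ge\Lambda(A,\eta)+t\big)\le C\,\frac{\operatorname{tr}V}{t^2}\,e^{-ch(t)} .$$

**Remark 3.** For general $A$, this prefactor cannot be replaced by $r$. Let $S$ be the direct sum of the dilation of a vector in $\mathbb R^N$ and an $N\times N$ diagonal matrix, both with independent Gaussian entries of variance $1/N$. Take $A=(-3I)\oplus0$. Then $r$ is bounded, $\kappa$ and $\Lambda(A,\eta)$ are $O(N^{-1/2})$, and $\lambda_{\max}(A+S)$ is of order $\sqrt{\log N/N}$.

Fix $\delta=1/50$. We first replace $S$ by a series whose variances and jump sizes both decay geometrically.

**Lemma 3.1.** There are independent Poisson sums $Y_0,Y_1,\dots$ such that $Y_j$ has covariance map $\delta(1-\delta)^j\eta$ and jumps at most $5(1-\delta)^{j/4}U$. Their sum $Z$ is a Poisson sum, and
$$\mathbb E\operatorname{tr}f(A+S)\le\mathbb E\operatorname{tr}f(A+Z)$$
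for every self-adjoint $A$ and every smooth $f\ge0$ with $f^{(4)}\ge0$.

*Proof.* Let $q_j=\delta(1-\delta)^j$, $s_j=5(1-\delta)^{j/4}$ and $w=\sum q_js_j$. Bernoulli's inequality gives $w\ge4$. Let $m_j$ put the masses $q_j(1\pm1/w)/(2s_j^2)$ at the points $\pm s_j$, and let $m=\sum m_j$. Then
$$m(\mathbb R)\le\tfrac2{25},\qquad\int s^2dm=\int s^3dm=1,\qquad\int_{s\ge1}s^3dm\ge\tfrac{w+1}2-1\ge\tfrac32 .$$
Let $Y_j$ have as intensity the image of $m_j\otimes\sum_i\operatorname{law}(X_i)$ under $(s,x)\mapsto sx$. Then $Z$ has the law of a sum $\sum_iW_i$ of independent terms, where $W_i$ is the Poisson sum built in the same way from $m\otimes\operatorname{law}(X_i)$. The moment tensors of $W_i$ and $X_i$ agree up to order three.

Fix $M$, and let $\rho(x)$ be $\operatorname{tr}f(M+x)$ minus its cubic Taylor polynomial in $x$. With $g(u)=\operatorname{tr}f(M+ux)$,
$$\rho(sx)=\frac16\int_0^s(s-u)^3g^{(4)}(u)\,du .$$
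By Fact 2, $\rho\ge0$ and $\rho(sx)\ge s^3\rho(x)$ for $s\ge1$. Keeping only the event that $W_i$ has exactly one point, we get
$$\mathbb E\rho(W_i)\ge\tfrac32e^{-2/25}\,\mathbb E\rho(X_i)\ge\mathbb E\rho(X_i).$$
Hence $\mathbb E\operatorname{tr}f(M+X_i)\le\mathbb E\operatorname{tr}f(M+W_i)$. Replace the summands one at a time. ∎

**Lemma 3.2.** Let $\lambda\ge\lambda_{\max}(A)$ and $h(t)\ge20$. Suppose that $\mathbb P(\lambda_{\max}(A+Z)>\lambda+s)\le De^{-c_0h(s)}$ for all $s\ge t/4$. Then, with constants depending only on $c_0$,
$$\mathbb P\big(\lambda_{\max}(A+S)\ge\lambda+t\big)\le\frac{C\sqrt D\,\operatorname{tr}V}{(\lambda+t/2-\lambda_{\max}(A))^2}\,e^{-ch(t)} .$$

*Proof.* Put $\ell=\lambda+t/2$, $g=\ell-\lambda_{\max}(A)$ and $\zeta=(\lambda_{\max}(A+Z)-\ell)_+$. Mollification gives a smooth $f$ with $f^{(4)}\ge0$ lying between $(x-\ell-t/4)_+^4$ and $(x-\ell)_+^4$. At most $\|Z\|_{\rm F}^2/g^2$ eigenvalues of $A+Z$ exceed $\ell$. By Lemma 3.1, the probability in question is at most
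$$(4/t)^4g^{-2}\,\mathbb E\big[\zeta^4\|Z\|_{\rm F}^2\big].$$

Write $\|Z\|_{\rm F}^2=\sum_a\|x_a\|_{\rm F}^2+\sum_{a\ne b}\operatorname{tr}x_ax_b$. The last sum has second moment at most $2(\operatorname{tr}V)^2$. The jumps are at most $5U\le t/4$. Mecke's formula for the first sum and the Cauchy–Schwarz inequality for the second give
$$\mathbb E\big[\zeta^4\|Z\|_{\rm F}^2\big]\le3\operatorname{tr}V\,\big(\mathbb E(\lambda_{\max}(A+Z)-\lambda-t/4)_+^8\big)^{1/2}.$$
Since $h(s)\ge sh(t)/(4t)$ for $s\ge t/4$, the last expectation is at most $CDt^8e^{-ch(t)}$. ∎

The next lemma shows that making a fixed fraction of the free model random barely moves its edge.

**Lemma 3.3.** Let $Y$ be a Poisson sum with covariance map $\delta\eta$ and jumps at most $b$. For every self-adjoint $A$ and $t>0$,
$$\mathbb P\Big(\Lambda\big(A+Y,(1-\delta)\eta\big)>\Lambda(A,\eta)+3t\Big)\le C\Big(1+\frac{\operatorname{tr}V}{t^2}\Big)^4\exp\Big(-\frac{ct^2}{\kappa^2+bt}\Big).$$

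*Proof.* See Appendix A. ∎

*Proof of Theorem 3.2.* If $h(t)<20$, use $\mathbb P(\|S\|_{\rm F}\ge t)\le\operatorname{tr}V/t^2$ and Fact 1(a). Assume from now on that $h(t)\ge20$.

Let $s\ge t/4$, $\omega=(1-\delta)^{1/8}$ and $t_j=(1-\omega)\omega^js/3$, so that $\sum3t_j=s$. Conditionally on $Y_0,\dots,Y_{j-1}$, apply Lemma 3.3 to $Y_j$. The mean is $A+\sum_{i<j}Y_i$, the map is $(1-\delta)^j\eta$, and the deviation is $t_j$. The failure probability is at most
$$C(1+\operatorname{tr}V/s^2)^4\exp(-c\,\omega^{-j}h(s)).$$
Only finitely many $Y_j$ are nonzero. Summing over $j$ and using Fact 1(a), we obtain
$$\mathbb P\big(\lambda_{\max}(A+Z)>\Lambda(A,\eta)+s\big)\le C(1+\operatorname{tr}V/s^2)^4e^{-ch(s)} .$$

Put $y=\operatorname{tr}V/t^2$. Lemma 3.2 bounds the probability in the theorem by $Cy(1+y)^2e^{-ch(t)}$. This suffices if $y\le1$. If $y>1$, take the cube root of the bound, which is allowed because probabilities are at most $1$. ∎

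Theorem 3.2 exceeds the bound of Theorem 3.1 by the factor $(\sigma/t)^2$. When this factor is large compared with $r$, we reduce the problem to one in dimension $O(r)$.

**Lemma 3.4.** Let $Z$ be a Poisson sum with covariance map $\eta$ and jumps at most $b$. If $\sigma=1$ and $\max(\kappa,b)\le t\le1$, then
$$\mathbb P\big(\lambda_{\max}(Z)>\Lambda+10t\big)\le Cr^C\Big(\sqrt t+\exp\Big(-\frac{ct^2}{\kappa^2+bt}\Big)\Big).$$

*Proof.* See Appendix B. ∎

*Proof of Theorem 3.1.* Rescale so that $\sigma=1$, and take $Z$ from Lemma 3.1. We claim that for all $s>0$,
$$\mathbb P\big(\lambda_{\max}(Z)>\Lambda+10s\big)\le Cr^Ce^{-ch(s)} .\tag{3.1}$$
We may assume $h(s)\ge5$, so that $\max(\kappa,5U)\le s$. By Theorem 3.2 and Fact 4, the left side is at most $Crs^{-2}e^{-c_1h(s)}$. This proves (3.1) when $s\ge e^{-c_1h(s)/4}$. For smaller $s$, Lemma 3.4 proves it.

The theorem is trivial when $h(t)<20$. Otherwise apply Lemma 3.2 with $A=0$ and $\lambda=\Lambda\ge\sigma$. This gives $\mathbb P(\lambda_{\max}(S)\ge\Lambda+t)\le Cr^Ce^{-ch(t)}$. Taking a root of this bound reduces the power of $r$ to one. The same argument applies to $-S$. ∎

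We now state the version for rectangular matrices.

**Corollary 3.1.** Let $S$ be a sum of independent centered $d_1\times d_2$ matrices of norm at most $U$, with $v$ defined as above. Put $\sigma_1^2=\|\mathbb ESS^*\|$, $\sigma_2^2=\|\mathbb ES^*S\|$ and $\tilde r=\mathbb E\|S\|_{\rm F}^2/\max(\sigma_1^2,\sigma_2^2)$. For all $t>0$,
$$\mathbb P(\|S\|\ge\sigma_1+\sigma_2+t)\le C\tilde r\exp\Big(-\frac{ct^2}{v^2+Ut}\Big).$$

*Proof.* The dilation $\begin{pmatrix}0&S\\S^*&0\end{pmatrix}$ has effective rank $2\tilde r$ and satisfies $\kappa\le\sqrt2v$. The choice $K=\sigma_2I\oplus\sigma_1I$ shows that $\Lambda\le\sigma_1+\sigma_2$. ∎

A standard truncation, as in [Tro26], removes the boundedness assumption.

**Corollary 3.2.** Let the $X_i$ be independent, centered, self-adjoint and square integrable. For all $U,t>0$,
$$\mathbb P\big(\|S\|\ge\|S_{\rm free}\|+t\big)\le2\,\mathbb P\big(\max_i\|X_i\|>U\big)+Cre^{-ch(t)} .$$

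*Proof.* We may assume that $t\ge4\kappa$ and $\sum_i\mathbb P(\|X_i\|>U)\le1$, since otherwise the right side is at least $1$. Let $S'$ be the centered sum of the matrices $X_i1_{\|X_i\|\le U}$. By Fact 1(c) and the Cauchy–Schwarz inequality, the subtracted mean has norm at most $\kappa$.

The covariance of $S'$ is dominated by that of $S$. Choose an independent Gaussian $\Gamma$ such that $S'+\Gamma$ has covariance map $\eta$. Then use $\|S'\|\le\max_\pm\|S'\pm\Gamma\|$, Theorem 3.1 and Fact 4. ∎

### 3.1. Extension to self-adjoint operators

Both theorems hold on a separable Hilbert space when $A$ is bounded and $\mathbb E\|X_i\|_{\rm F}^2<\infty$. In Definition 2.1, $K$ now ranges over bounded positive operators with bounded inverse.

To see this, let $P_m$ be finite rank projections increasing to $I$, and apply the theorems to $P_mAP_m$ and $P_mSP_m$. Compression does not increase $U$, $\kappa$ or $\operatorname{tr}V$. It does not increase $\Lambda(A,\eta)$ either, because $(P_mKP_m)^{-1}\oplus0\preceq K^{-1}$. The compressed values of $\sigma$ converge to $\sigma$. The compressed norms and largest eigenvalues increase to $\|S\|$ and to the top of the spectrum of $A+S$. Let $m\to\infty$.

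## 4. Examples: random vectors and covariance operators

Let $Y_i$ be independent centered vectors in a Hilbert space with $\|Y_i\|\le U$. Put $\sigma^2=\sum\mathbb E\|Y_i\|^2$ and $w^2=\|\sum\mathbb EY_iY_i^*\|$. In Corollary 3.1 we have $\tilde r=1$, $\sigma_2=\sigma$ and $\sigma_1=v=w$. Hence
$$\mathbb P\Big(\Big\|\sum_iY_i\Big\|\ge\sigma+t\Big)\le C\exp\Big(-\frac{ct^2}{w^2+Ut}\Big).$$
The vector inequality in [Min17] has $\sigma^2$ in place of $w^2$. This special case can also be approached through $U$-statistics [GLZ00]. We include it to show that no logarithm is left when the effective rank is bounded.

Next let $Y_i$ be i.i.d. copies of $Y$, with $\|Y\|^2\le R$ and $\mathbb EYY^*=\Sigma$. Put $\hat\Sigma=n^{-1}\sum Y_iY_i^*$ and $\gamma^2=\sup_{\|M\|_{\rm F}\le1}\operatorname{Var}\langle Y,MY\rangle$. Then
$$\mathbb P\Big(\|\hat\Sigma-\Sigma\|\ge2\sqrt{R\|\Sigma\|/n}+t\Big)\le C\,\frac{\operatorname{tr}\Sigma}{\|\Sigma\|}\exp\Big(-\frac{cnt^2}{\gamma^2+Rt}\Big).$$
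Indeed, $V\preceq R\Sigma/n$ and $v^2=\gamma^2/n$. Let $\bar\sigma^2=R\|\Sigma\|/n$. Use Theorem 3.1 if $\sigma\ge\bar\sigma/2$. Otherwise use Theorem 3.2 for $\pm(\hat\Sigma-\Sigma)$ with deviation $\bar\sigma+t$. Inequality (1.1) would give $R\|\Sigma\|$ in place of $\gamma^2$.

## Appendix A. Proof of Lemma 3.3

**Step 1: normalization.** Choose $K_0\succ0$ with $A+K_0+\eta(K_0^{-1})\preceq\Lambda(A,\eta)+t$. The map
$$W\mapsto t+\tfrac12\eta\big(K_0^{-1}-(K_0+W)^{-1}\big)$$
is monotone and bounded on the positive cone. Its iterates starting from $0$ therefore increase to a fixed point $W\succeq t$.

Put $K=K_0+W$ and $G=K^{-1}$. Since $GWG\preceq K_0^{-1}-G$,
$$K\succeq W,\qquad\eta(GWG)\preceq2W,\qquad A+K+\eta(G)+W\preceq\Lambda(A,\eta)+3t .$$
Let $\Sigma=\delta\eta(G)$ and $K(u)=K-uY+u^2\Sigma$. It suffices to show that, with the required probability,
$$K(1)\succ0\quad\text{and}\quad\eta(K(1)^{-1})\preceq\eta(G)+W.\tag{A.1}$$
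Indeed, $K(1)$ is then a suitable test matrix for $\Lambda(A+Y,(1-\delta)\eta)$.

Multiply $K$, $Y$ and all $A_j$ by $W^{-1/2}$ on both sides, and keep the same notation. Now
$$W=I,\qquad G\preceq I,\qquad\eta(G^2)\preceq2 .$$
The new values of $\kappa$, $b$ and $\operatorname{tr}V$ are at most the old values of $\kappa/t$, $b/t$ and $\operatorname{tr}V/t^2$. Set
$$\varepsilon=\tfrac1{300},\qquad p=\lfloor\varepsilon/\max(\kappa^2,b)\rfloor,\qquad D=2+\operatorname{tr}V.$$
We show that (A.1) fails with probability at most $CD^42^{-p}$. We may assume $p\ge2$.

Let $\mathcal A_1$ be the block column $(A_j)_{j\ge1}$, and let $\mathcal A$ be this column with the extra block $A_0=I/6$. Matrices act on block columns blockwise. Consider
$$\mathcal L(u)=\begin{pmatrix}I+\eta(G)&\mathcal A^*\\ \mathcal A&K(u)\end{pmatrix}=\mathcal L_0-u\mathcal Y+u^2\mathcal S .$$
Taking Schur complements shows that $\mathcal L_0\succ0$, and that $\mathcal L(1)\succ0$ implies (A.1).

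**Step 2: inversion on low chaoses.** Compress the operators of Fact 3 to the chaoses of order at most $p$. Let $\Pi$ be the projection onto those of order less than $p$. Define
$$\hat K(u)=K-u(\mathbf a+\mathbf a^*+\mathbf n)+u^2\Sigma\Pi,$$
and let $\hat{\mathcal L}(u)$ be $\mathcal L(u)$ with $\hat K(u)$ in place of $K(u)$. For complex $|u|\le2$,
$$\hat K(u)=(1-u\mathbf aG)K(1-uG\mathbf a^*)-E_0,\qquad E_0=u\mathbf n+u^2(\mathbf aG\mathbf a^*-\Sigma\Pi).$$
Fact 3 gives
$$\|E_0\|\le3\varepsilon,\qquad\|G\mathbf a^*\|^2\le3\delta\le\tfrac1{16},\qquad\|\mathbf aG\mathcal A_1\|\le\varepsilon .$$

Thus $R=(1-uG\mathbf a^*)^{-1}$ and $R'=(1-u\mathbf aG)^{-1}$ have norm at most $2$, and $E=R'E_0R$ has norm at most $12\varepsilon$. Put
$$T=(K-E)^{-1}=(1-GE)^{-1}G=G(1-EG)^{-1}.$$
Then $\|T\|\le2$, and $\hat K(u)^{-1}=RTR'$ has norm at most $8$.

Since $\|G\mathcal A_1\|\le\sqrt2$, both $T\mathcal A_1$ and $\mathcal A_1^*T$ have norm at most $2\sqrt2$. Moreover $T-G=GET$. The operators $R'\mathcal A_1-\mathcal A_1=uR'\mathbf aG\mathcal A_1$ and $\mathcal A_1^*R-\mathcal A_1^*=u\mathcal A_1^*G\mathbf a^*R$ have norm at most $4\varepsilon$. Consequently,
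$$\|\mathcal A_1^*\hat K(u)^{-1}\mathcal A_1-\eta(G)\|\le48\varepsilon+24\varepsilon+32\varepsilon^2\le\tfrac14 .$$

The Schur complement $I+\eta(G)-\mathcal A^*\hat K(u)^{-1}\mathcal A$ is therefore within $\frac14+\frac8{36}<\frac12$ of $I$. The same estimates bound $\hat K(u)^{-1}\mathcal A$ and $\mathcal A^*\hat K(u)^{-1}$ by an absolute constant. Block inversion now gives $\|\hat{\mathcal L}(u)^{-1}\|\le C$ for $|u|\le2$.

**Step 3: Taylor coefficients.** Let $\iota=\binom I0$, and expand $\mathcal L(u)^{-1}\iota=\sum_ku^k\Psi_k$ near zero. With $\Psi_{-1}=0$,
$$\Psi_0=\binom{I}{-G\mathcal A}(I-G/36)^{-1},\qquad\mathcal L_0\Psi_k=\mathcal Y\Psi_{k-1}-\mathcal S\Psi_{k-2}\quad(k\ge1).$$
By induction, $\Psi_k$ lies in the chaoses of order at most $k$. For $k\le p$, it is therefore also the $k$th Taylor coefficient of
$$\hat{\mathcal L}(u)^{-1}\iota=\Psi_0+\hat{\mathcal L}(u)^{-1}(u\mathcal Y-u^2\mathcal S)\Psi_0 .$$
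We have $\|\mathcal A\|^2\le D$, $\mathbb E\|Y\|_{\rm F}^2\le D$ and $\|\Sigma\|_{\rm F}\le D$. Cauchy's estimate on the circle $|u|=2$ yields
$$\big(\mathbb E\|\Psi_k\|_{\rm F}^2\big)^{1/2}\le CD^{3/2}2^{-k},\qquad1\le k\le p.\tag{A.2}$$

**Step 4: conclusion.** Suppose that $\mathcal L(1)$ is not positive definite. Let $u\in(0,1]$ be the first point at which $\mathcal L(u)$ is singular, so that $\mathcal L(u)\succeq0$. The principal block containing $A_0$, together with $I+\eta(G)\preceq D$, shows that $K(u)\succeq1/(36D)$.

Hence $\mathcal L(u)$ has a null vector $(\xi,-K(u)^{-1}\mathcal A\xi)$ with $\|\xi\|=1$. Its norm is at most $37D^{3/2}$. Pair it with the identity
$$\mathcal L(u)\sum_{k\le p}u^k\Psi_k=\iota-u^{p+1}(\mathcal Y\Psi_p-\mathcal S\Psi_{p-1})+u^{p+2}\mathcal S\Psi_p .$$
This gives
$$1\le37D^{3/2}\big((\|Y\|+D)\|\Psi_p\|+D\|\Psi_{p-1}\|\big).$$
By (A.2), the right side has expectation at most $CD^42^{-p}$. Markov's inequality completes the proof. ∎

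## Appendix B. Proof of Lemma 3.4

In this appendix, $\lesssim$ hides factors $Cr^C$, and $h=t^2/(\kappa^2+bt)$. Let $P$ be the spectral projection of $V$ for the eigenvalues above $1/64$. Its rank $k$ is at most $64r$. We may assume $8k\sqrt t\le1$, since otherwise the claim is trivial. Put
$$Q=I-P,\qquad R=QZP,\qquad T=QZQ,\qquad z=\Lambda+2t\in[1,4].$$

**Step 1: Schur complement.** The free edge of $T$ is at most $1/4$. By Theorem 3.2, $\lambda_{\max}(T)\le1/2$ outside an event of probability $\lesssim e^{-c/t}\lesssim t$. When $\lambda_{\max}(T)\le 1/2$,
$$F:=PZP+R^*(z-T)^{-1}R\preceq PZP+\frac{R^*R}z+\frac{R^*TR}{z^2}+2R^*T^2R,\tag{B.1}$$
and $F\preceq z+8t$ implies $\lambda_{\max}(Z)\le z+8t=\Lambda+10t$.

We estimate the last two terms in (B.1) using Fact 3 with covariance map $\eta$. For a unit vector $e$ in the range of $P$,
$$\varphi:=TRe=Q(\mathbf a+\mathbf n+\mathbf a^*)Q\mathbf a^*e .$$
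Since $QVP=0$, Fact 1(c) gives $\|Q\eta(Q)P\|=\|Q\eta(P)P\|\le k\kappa^2$. This bounds the $L^2$ norm of the first summand. The second has norm at most $b$. The squared norm of the third is at most $\|\eta(QVQ)\|+\kappa^2\le(r+1)\kappa^2$. Thus $\|\varphi\|\lesssim t$.

Next, $R^*TRe=P(\mathbf a+\mathbf a^*+\mathbf n)\varphi$. On chaoses of order at most two, $\|P\mathbf a^*\|^2\le(k+2)\kappa^2$ and $\|\mathbf n\|\le2b$. Hence $\|P(\mathbf a^*+\mathbf n)\varphi\|\lesssim t^2$. Furthermore,
$$P\mathbf a\varphi=m_3e+P\mathbf aQ\mathbf a^*(Q\mathbf a^*e),\qquad m_3=\int PxQxQxP\,d\mu\preceq b .$$
The last summand has norm at most $\|P\eta(Q)Q\|+\kappa^2\lesssim t^2$.

It follows that $\mathbb E\|TR\|_{\rm F}^2+\mathbb E\|R^*TR-m_3\|_{\rm F}\lesssim t^2$. By Markov's inequality, the last two terms in (B.1) are together $\preceq3t$ outside an event of probability $\lesssim t$.

Now write $R^*R=P\eta(Q)P+J+N$, where
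$$J=\sum_aPx_aQx_aP-P\eta(Q)P,\qquad N=\sum_{a\ne a'}Px_aQx_{a'}P .$$
The compensated sum $J$ has jumps at most $b^2$ and matrix variance at most $b^2$. The matrix Bernstein inequality [Tro12], applied to binomial approximations of $J$, gives $\mathbb P(\lambda_{\max}(J)>t)\le ke^{-h/3}$.

It remains to prove that
$$\mathbb P\big(\lambda_{\max}(M)>z+4t\big)\lesssim t+e^{-ch},\tag{B.2}$$
where $M=A_*+PZP+N/z$ and $A_*=P\eta(Q)P/z$.

**Step 2: a model of dimension $k$.** Let $\Gamma$ be an independent centered Gaussian matrix with the covariance of $N$, and put $M'=A_*+PZP+\Gamma/z$. The covariance map $\eta_*$ of $M'-A_*$ has coefficients
$$PA_jP\qquad\text{and}\qquad P(A_iQA_j+A_jQA_i)P/(\sqrt2z).$$
For $B=PBP$, it follows that
$$\eta_*(B)=P\eta(B)P+z^{-2}P\eta(Q\eta(B)Q)P+z^{-2}\sum_{i,j}PA_iQA_jBA_iQA_jP.\tag{B.3}$$
By (2.1), the last sum has norm at most $\kappa^2\|B\|$. Together with Fact 1(c), this gives $\operatorname{tr}\eta_*(P)\lesssim t^2$.

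The parameter $\kappa$ of $\eta_*$ is at most $C\kappa$. To see this, expand (2.1) for $\eta_*$ into a bounded number of sums. A typical one is
$$\sum_{i,j,l,m}\langle QA_lx_{ij},\,A_mBA_i\,QA_jy_{lm}\rangle .$$
Apply (2.1) in $(i,m)$ and the Cauchy–Schwarz inequality in $(j,l)$. The result is $\kappa^2\sigma^2\|B\|\|x\|\|y\|$, and $\sigma=1$. Sums involving the coefficients $PA_jP$ are treated in the same way, with $j$ or $l$ absent.

We now bound $\Lambda(A_*,\eta_*)$. Adding $t$ to a near-minimizer in Definition 2.1 gives $K\succeq t$ with $K+\eta(K^{-1})\preceq z$. Let $G_*$ be the inverse of $PKP$ on the range of $P$, extended by zero. Put
$$H=Q/z+Q\eta(G_*)Q/z^2,\qquad L=G_*KQ .$$
Then $\|G_*\|\le1/t$ and $\|\eta(G_*)\|\le k\kappa^2/t\le1$, so $\|H\|\le2$.

Since $K^{-1}\succeq G_*$, we have $QKQ\preceq z-Q\eta(G_*)Q$ on the range of $Q$. Thus $(QKQ)^{-1}\succeq H$ there. Block inversion gives
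$$K^{-1}\succeq G_*+(Q-L)H(Q-L)^*\succeq G_*+H-LH-HL^* .$$
The matrix $L$ has rank at most $k$. Also $\|L\|^2\le z/t$, because $QKG_*KQ\preceq QKQ\preceq z$. By Fact 1(c),
$$\|\eta(LH+HL^*)\|\le8kt^{3/2}\le t .$$

Compress the inequality $K+\eta(K^{-1})\preceq z$ to the range of $P$ and use (B.3). We obtain
$$A_*+PKP+\eta_*(G_*)\preceq z+t+\kappa^2/t\preceq z+2t .$$
Hence $\Lambda(A_*,\eta_*)\le z+2t$. Theorem 3.2 and Fact 4 give
$$\mathbb P\big(\lambda_{\max}(M')>z+3t\big)\lesssim e^{-ch}.\tag{B.4}$$

**Step 3: comparison of $M$ and $M'$.** Take a smooth $f$ with $0\le f\le1$ that vanishes on $(-\infty,z+3t]$ and equals $1$ on $[z+4t,\infty)$. We choose it as a rescaling of a fixed function, and let $\Phi=\operatorname{tr}f$ on $k\times k$ matrices. Fourier inversion of $f'$ and Duhamel's formula give $\|D^l\Phi\|\lesssim t^{-l}$ for $1\le l\le3$. In view of (B.4), estimate (B.2) follows once we show
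$$|\mathbb E\Phi(M)-\mathbb E\Phi(M')|\lesssim t.\tag{B.5}$$

Give the Poisson points independent uniform arrival times in $[0,1]$. Define $Z_s$, $N_s$ and $M_s$ from the points that have arrived by time $s$. A point $x$ arriving at time $s$ changes $M_s$ by $\ell(x)+\nu_s(x)$, where
$$\ell(x)=PxP,\qquad\nu_s(x)=(PZ_{s-}QxP+PxQZ_{s-}P)/z .$$
Note that $\int\nu_s\,d\mu=0$. The tensor $\Theta_s=\int\nu_s\otimes\nu_s\,d\mu$ has mean $\frac{d}{ds}\operatorname{Cov}(N_s/z)$.

Let $M'_s=A_*+PZ_sP+\Gamma_s/z$, where $\Gamma_s$ is an independent centered Gaussian process with independent increments and $\operatorname{Cov}\Gamma_s=\operatorname{Cov}N_s$. Put $\Phi_s(m)=\mathbb E\Phi(m+M_1'-M_s')$. By Dynkin's formula, $\mathbb E\Phi(M)-\mathbb E\Phi(M')$ equals
$$\int_0^1\mathbb E\Big[\int\big(\Phi_s(M_s+\ell+\nu_s)-\Phi_s(M_s+\ell)\big)d\mu-\tfrac12\langle D^2\Phi_s(M_s),\mathbb E\Theta_s\rangle\Big]ds .$$
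Expand around $M_s$, writing $|\cdot|$ for Euclidean norms. The integrand in $s$ is
$$\lesssim t^{-2}\,\mathbb E\Big|\int\ell\otimes\nu_s\,d\mu\Big|+t^{-2}\,\mathbb E|\Theta_s-\mathbb E\Theta_s|+t^{-3}\,\mathbb E\int\big(|\ell|^2|\nu_s|+|\nu_s|^3\big)d\mu .\tag{B.6}$$

We bound the three terms entrywise, with $e,e'$ denoting unit vectors. Fact 1(c) and the fourth moment formula for Poisson sums give
$$\|\langle w,Z_se\rangle\|_{L^4}\le Ct\|w\|\quad\text{for every fixed vector } w.\tag{B.7}$$

*First term.* An entry of $\int\ell\otimes\nu_s\,d\mu$ is a sum of two terms of the form $\langle w,Z_se\rangle/z$ or their conjugates. Here $w=\int g(x)Qxe'\,d\mu$ for a function $g$ with $\int|g|^2d\mu\le\kappa^2$. Fact 1(c) gives $\|w\|\le\kappa^2$. By (B.7), the first expectation in (B.6) is $\lesssim t^3$.

*Second term.* An entry of $\Theta_s$ is a sum of four terms $q(Z_se,Z_se')$, where $q$ is real-bilinear and $|q(u,u')|\le\kappa^2\|u\|\|u'\|$. By the Poincaré inequality and Fact 1(c), each has variance at most $C(\kappa^6+\kappa^4b^2)$. The second expectation is therefore $\lesssim t^3$.

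*Third term.* By (B.7), the $L^4$ norm of $|\nu_s(x)|$ is $\lesssim t\|xP\|_{\rm F}\lesssim t^2$. Also $\int|\ell|^2d\mu\le k^2\kappa^2$ and $\int\|xP\|_{\rm F}^2d\mu\le k$. The third expectation is therefore $\lesssim t^4$.

Thus (B.6) is $\lesssim t$. This proves (B.5) and the lemma. ∎
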